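\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\tP}{\tilde P}
\newcommand{\tE}{\tilde E}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\mathsf p}

\title{Long-range self-avoiding walk converges to\\ $\alpha$-stable processes if and only if $d\ge 2\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract:}
We study strictly self-avoiding walk on $\Z^d$ with step weights that decay like $|x|^{-d-\alpha}$. For $\alpha<2$ we show that the rescaled walk converges to $\alpha$-stable L\'evy motion precisely when $d\ge2\alpha$. No small parameter is assumed. At the critical dimension $d=2\alpha$, the total weight of $n$-step walks is asymptotic to $Az_c^{-n}(\log n)^{1/4}$, and the spatial scale is $n^{1/\alpha}(\log n)^{1/(4\alpha)}$. Heydenreich (2011) obtained the stable limit for $d>2\alpha$ and sufficiently spread-out steps.}
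\end{quote}

\section{Introduction and results}

\subsection{The model}
Let $d\ge1$ and $\alpha>0$. The \emph{step distribution} is any probability distribution $D$ on $\Z^d$ with
\begin{equation}\label{D}
D(0)=0,\qquad D(-x)=D(x),\qquad D(x)\sim c_D|x|^{-d-\alpha}\quad\text{as }|x|\to\infty,
\end{equation}
where $c_D>0$. This includes the distributions of \cite{Hey} for every value of their spread-out parameter $L$.

An $n$-step self-avoiding walk is a sequence $\om=(\om_0,\dots,\om_n)$ of distinct sites with $\om_0=0$. Its weight is $\prod_iD(\om_i-\om_{i-1})$. Let $c_n$ be the total weight of these walks, and let $\Q_n$ be the probability measure obtained by dividing the weights by $c_n$. By submultiplicativity, $z_c=\lim c_n^{-1/n}\in[1,\infty)$ exists and $c_nz_c^n\ge1$. For $\alpha<2$, Riemann sum approximation gives
\[
\sum_xD(x)[1-\cos(k\cdot x)]\sim v_\alpha|k|^\alpha\quad\text{as }k\to0,\qquad
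v_\alpha=c_D\int_{\R^d}\frac{1-\cos y_1}{|y|^{d+\alpha}}\,dy.
\]
The letters $c,C$ denote positive constants that may depend on $D$ and change from line to line. We write $f\asymp g$ if $cg\le f\le Cg$, and $B_r=\{x\in\Z^d:|x|\le r\}$.

\subsection{The total weight of $n$-step walks}
\begin{theorem}[Asymptotics of $c_n$]\label{T:cn}
Assume \eqref{D}. There is a constant $A\in(0,\infty)$ such that, as $n\to\infty$,
\[
c_n\sim\begin{cases}Az_c^{-n}&\text{if }d>2\alpha,\\ Az_c^{-n}(\log n)^{1/4}&\text{if }d=2\alpha<4.\end{cases}
\]
\end{theorem}
The second case consists of the pairs $(d,\alpha)=(1,\frac12),(2,1),(3,\frac32)$.

\subsection{Convergence to $\alpha$-stable processes and Brownian motion}
Given $b_n>0$ and $\om$ with law $\Q_n$, put $X_n(t)=\om_{\lfloor nt\rfloor}/b_n$ for $t\in[0,1]$. For $\alpha<2$ let $X^{(\alpha)}$ be the L\'evy process with $Ee^{ik\cdot X^{(\alpha)}(t)}=e^{-t|k|^\alpha}$. Convergence of processes means convergence in distribution in the Skorokhod $J_1$ topology on $[0,1]$.

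\begin{theorem}[Convergence at and above the critical dimension]\label{T:stable}
Assume \eqref{D} with $\alpha<2$ and $d\ge2\alpha$, and let $b_n=(v_\alpha z_c^{n+1}c_n\,n)^{1/\alpha}$. Then $X_n$ converges to $X^{(\alpha)}$.
\end{theorem}
By Theorem \ref{T:cn}, $b_n$ is asymptotic to a multiple of $n^{1/\alpha}$ for $d>2\alpha$, and to a multiple of $n^{1/\alpha}(\log n)^{1/(4\alpha)}$ for $d=2\alpha$. The condition on $d$ cannot be relaxed.

\begin{theorem}[No convergence below the critical dimension]\label{T:no}
Assume \eqref{D} with $\alpha<2$ and $d<2\alpha$. There is no nondecreasing sequence $b_n$ for which $X_n$ converges to $X^{(\alpha)}$.
\end{theorem}

The method also covers part of the diffusive regime.

\begin{theorem}[Brownian limit]\label{T:BM}
Assume \eqref{D} with $\alpha\ge2$ and $d>2\alpha$, and let $D$ be invariant under the lattice symmetries. There is $\sigma>0$ such that $X_n$ converges to standard Brownian motion, with $b_n=\sigma\sqrt n$ if $\alpha>2$ and $b_n=\sigma\sqrt{n\log n}$ if $\alpha=2$.
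\end{theorem}

\subsection{Discussion and related work}
Heydenreich \cite{Hey}, building on \cite{HHS}, proves convergence for $d>2(\alpha\wedge2)$ when $L$ is large. Chen and Sakai obtain the gyration radius \cite{CS11} and the critical two-point function \cite{CS15,CS19}, the latter also for $\alpha=2$, $d=4$. These works use the lace expansion and need large $L$. Theorems \ref{T:stable} and \ref{T:BM} remove that condition from the theorem of \cite{Hey} for all $\alpha\le2$. For $\alpha<2$ we add the critical dimension and the converse. We do not treat $\alpha\ge2$ with $d\le2\alpha$, and we do not identify the scaling limit for $d<2\alpha$.

The exponent $1/4$ agrees with the renormalization group prediction for the long-range $O(n)$ model at $n=0$, see \cite{FMN}. Bauerschmidt, Brydges and Slade \cite{BBS} prove the corresponding correction for the susceptibility of weakly self-avoiding walk on $\Z^4$ at small coupling, and Brydges and Imbrie \cite{BI} treat the end-to-end distance on a hierarchical lattice. We know of no earlier result of this kind for a strictly self-avoiding walk. Slightly below $d=2\alpha$, Slade \cite{Sla} finds non-mean-field exponents for a weakly self-avoiding model. Simulations for $d=1$ and $\alpha>1/2$ are reported in \cite{ZLHFD}.

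The closest work in method is that of Hutchcroft on long-range percolation \cite{HutI,HutIII}, and our plan follows his. One cuts off the kernel at a scale $r$, differentiates in $r$, proves that the interaction vanishes as $r\to\infty$, and then expands to second order. He points out in \cite{HutI} that his bootstrap above the critical dimension adapts to self-avoiding walk. Lemma \ref{L:barrier} and the case $d>2\alpha$ of Proposition \ref{P:weak} are such an adaptation. At the critical dimension the correlation inequalities of percolation are not available to us, and Section \ref{S:weak} uses a different argument. Our chains of blocks are related to the effective random walk of \cite{DMPS}. Inequality \eqref{sqrt} comes from \cite{Hut19}, and the bubble inequality in Lemma \ref{L:apriori} is classical \cite[Section 1.5]{MS}. We reprove both.

\section{The cut-off walk}

\subsection{Overview of proof}
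A \emph{walk} is from now on self-avoiding and starts at $0$. We identify it with its set of vertices when convenient. We write $|\om|$ for its number of \emph{vertices}, $\bar\om$ for its endpoint, and $\|\om\|=\max_i|\om_i|$. The translate $x+\om'$ meets $\om$ exactly when $x$ lies in the difference set $\om-\om'$. Put
\[
W(\om,\om')=\#(\om-\om')\le|\om|\,|\om'|.
\]

Let $J=z_cD$. Fix a nonincreasing $C^1$ function $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $J_r(x)=\psi(|x|/r)J(x)$ and $J_\infty=J$. A dot denotes the derivative with respect to $\log r$, and $r$ is always assumed to be large. Define
\[
h_r=\dot J_r\ge0,\qquad \La_r=\sum_x(J-J_r)(x),\qquad \lambda_r=\sum_xh_r(x)=-\dot\La_r .
\]
The function $h_r$ is supported in $B_{2r}$, and by \eqref{D}
\begin{equation}\label{kernel}
\La_r\sim cr^{-\alpha},\qquad\lambda_r\sim\alpha\La_r,\qquad\|h_r\|_\infty+\|J-J_r\|_\infty\le Cr^{-d-\alpha}.
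\end{equation}
For $s\in[0,1]$ give a walk the weight $\mu_r^s(\om)=e^{-s|\om|}\prod_iJ_r(\om_i-\om_{i-1})$, and let
\[
\chi_r(s)=\mu_r^s[1],\qquad N_r(s)=\mu_r^s[|\om|],\qquad U_r(s)=\mu_r^s\otimes\mu_r^s[W].
\]
These are finite for $s>0$, while $\chi_\infty(0)=\infty$. Let $P_r^s=\mu_r^s/\chi_r(s)$, with expectation $E_r^s$. We use the same symbols for several independent copies. Unless $s$ is mentioned it equals $0$, and we drop indices when a formula involves only one pair $(r,s)$. Finally, put
\[
\ell=\frac N\chi=E|\om|,\qquad V=\frac U{\chi^2}=EW,\qquad q=\frac N{\chi^2},\qquad g_r(s)=r^{-d}\La_r^2U_r(s).
\]
We call $g_r$ the \emph{coupling}. When $\La_r\chi_r\asymp1$, it is comparable to $r^{-d}V_r$, which bounds the chance that two cut-off walks meet after a random shift of size $r$.

The main work lies in the next two propositions. Both assume that $d>2\alpha$ or $d=2\alpha<4$.

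\begin{prop}\label{P:weak}
As $r\to\infty$, $g_r\to0$ and $1\le\La_r\chi_r\le1+Cg_r$.
\end{prop}

\begin{prop}\label{P:q}
For every $p\ge1$, $E_r|\om|^p\le C_p\ell_r^p$. There is $A'\in(0,\infty)$ such that
\[
q_r\to A',\ \ g_r\le Cr^{2\alpha-d}\quad\text{if }d>2\alpha;\qquad
q_r\sim A'(\log r)^{-1/4},\ \ g_r\le \frac C{\log r}\quad\text{if }d=2\alpha.
\]
\end{prop}

They are proved in Sections \ref{S:weak} and \ref{S:log}. In Section \ref{S:fixed} we use them to approximate an $n$-step walk by a chain of independent cut-off walks. Section \ref{S:no} treats $d<2\alpha$. The rest of the present section holds in every dimension.

\subsection{Differentiating in the cut-off}
Cut a walk at marked vertices and forget that the pieces avoid each other. Each cut duplicates a vertex and so costs a factor $e^s$. Since $W$ is subadditive in each argument, we get
\begin{equation}\label{basic}
\mu[|\om|^p]\le p!\,e^{ps}\chi^{p+1},\qquad U\le N^2,\qquad-\partial_s\chi=N,\qquad-\partial_sU\le4e^s\chi U .
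\end{equation}
Differentiating in $r$ marks a step. Reversing the part before that step gives, for a translation invariant function $F$ of the vertex set,
\begin{equation}\label{deriv}
\dot\mu[F]=\sum_xh(x)\,\mu\otimes\mu\big[F(\om^1\cup(x+\om^2));\ x\notin\om^1-\om^2\big].
\end{equation}
In our applications the right side is continuous in $r$ by dominated convergence. Write $h(S)=\sum_{x\in S}h(x)$. The case $F=1$ reads
\begin{equation}\label{chidot}
\dot\chi=\chi^2(\lambda-T_1),\qquad T_1:=E\,h(\om^1-\om^2)\le C\lambda r^{-d}V .
\end{equation}

\begin{lemma}\label{L:barrier}
Let $s>0$ and $\eps\in(0,\frac12]$. Suppose that $T_1<\eps\lambda_R$ at every scale $R\ge r$ with $\La_R\chi_R(s)=(1-\eps)^{-1}$. Then $\La_R\chi_R(s)\le(1-\eps)^{-1}$ for all $R\ge r$.
\end{lemma}
\begin{proof}
The function $y=1/(\La_R\chi_R(s))$ satisfies $\dot y=(\lambda/\La)(y-1+T_1/\lambda)$. Hence $\dot y<0$ whenever $y=1-\eps$, and $y$ cannot cross this level upwards. But $y\to\infty$ as $R\to\infty$, because $\chi_\infty(s)<\infty$.
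\end{proof}

\subsection{Chains of blocks}
Let $r\le R\le\infty$, and expand $J_R=J_r+(J_R-J_r)$ in every step. A walk then becomes a \emph{chain} of $K\ge1$ \emph{blocks}, weighted by $\mu_r^s$ and joined by $K-1$ \emph{links}, weighted by $J_R-J_r$. The measure $\mu_R^s$ arises by restricting to the event $\cS$ that the blocks are disjoint. The part of the chain on either side of a marked block has weight at most $1+\La_r\chi_R$. By subadditivity of $W$,
\begin{equation}\label{oneshot}
U_R(s)\le U_r(s)\big(1+\La_r\chi_R(s)\big)^4 .
\end{equation}
Dropping the restriction to $\cS$ gives
\begin{equation}\label{geo}
\chi_\infty(s)\le\frac{\chi_r(s)}{1-\La_r\chi_r(s)}\quad\text{if }\La_r\chi_r(s)<1.
\end{equation}
In particular $\La_r\chi_r(0)\ge1$.

Suppose that $R\ge2r$ and $\theta:=(\La_r-\La_R)\chi_r<1$, and put $m=1/(1-\theta)$. The unrestricted chains have total weight $m\chi_r$. Normalizing gives the \emph{free chain} $\tP$. Under it, $K$ is geometric with mean $m$, the blocks have law $P_r^s$, the links have law proportional to $J_R-J_r$, and all are independent. Moreover
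\begin{equation}\label{chain}
P_R^s=\tP(\,\cdot\mid\cS),\qquad\tP(\cS)=\chi_R/(m\chi_r).
\end{equation}
By \eqref{kernel}, a link takes any given value with probability at most $Cr^{-d}$. We refer to this as the \emph{link bound}. Conditioning on everything except one link between two given blocks shows that they meet with probability at most $Cr^{-d}V_r$.

If $s=0$ and $\La_r\chi_r\to1$, then for $R=Mr$ with $M$ fixed we have $m\to M^\alpha$ and $\tP(\cS)\to1$. In particular $P_R\le2\tP$ for large $r$.

\begin{lemma}\label{L:size}
If $\alpha<2$ and $\La_r\chi_r\to1$, then $E_r\|\om\|^2\le Cr^2$.
\end{lemma}
\begin{proof}
The expectation is finite by \eqref{basic}. Let $R=Mr$. Under $\tP$ the starting points of the blocks form a symmetric random walk, and a link has second moment at most $Cr^\alpha R^{2-\alpha}$. Doob's inequality gives, for large $r$,
\[
E_R\|\om\|^2\le CM^\alpha E_r\|\om\|^2+CR^2,
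\]
with $C$ independent of $M$. Choose $M$ with $CM^{\alpha-2}\le\frac12$ and iterate. This proves the claim for $r=M^j$. For $M^{j-1}\le r\le M^j$ use $P_r\le CP_{M^j}$.
\end{proof}

\section{The coupling vanishes: Proof of Proposition \ref{P:weak}}\label{S:weak}

\subsection{A small coupling stays small}
\begin{lemma}\label{L:stable}
Let $d\ge2\alpha$. There is $\eps_0>0$ such that, if $g_r(s)\le\eps_0$, then
\[
\La_R\chi_R(s)\le1+Cg_r(s)\quad\text{and}\quad g_R(s)\le Cg_r(s)\qquad\text{for all }R\ge r.
\]
\end{lemma}
\begin{proof}
By monotone convergence we may assume $s>0$. If $\La_R\chi_R\le2$, then \eqref{oneshot} gives
\[
g_R\le81\,g_r\,\frac{r^d\La_r^2}{R^d\La_R^2}\le Cg_r .
\]
If also $\La_R\chi_R\ge1$, then $T_1/\lambda_R\le Cg_R\le C_1g_r$ by \eqref{chidot}. Apply Lemma \ref{L:barrier} with $\eps=2C_1g_r$.
\end{proof}

It therefore suffices to show that $\liminf g_r=0$.

Let $d>2\alpha$. At a scale with $\La_R\chi_R(s)=2$, we have $T_1/\lambda_R\le CR^{2\alpha-d}$ by \eqref{basic}. Lemma \ref{L:barrier} and the limit $s\downarrow0$ give $\La_r\chi_r\le2$. Since $U\le\chi^4$, it follows that $g_r\le Cr^{2\alpha-d}$.

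For the rest of the section let $d=2\alpha<4$. We \emph{assume that $\liminf g_r>0$} and derive a contradiction. The assumption lets us continue any short walk to a very long one. Intersections at different scales then yield disjoint events, so they must be rare. This is incompatible with Lemma \ref{L:size}.

\subsection{Continuing a walk}
\begin{lemma}\label{L:dich}
For small $s>0$, $U_\infty(s)\ge c\chi_\infty(s)^4$. Moreover $\mu_\infty(|\om|\le j)\le Cj$ for all $j\geq1$.
\end{lemma}
\begin{proof}
Fix a small $\eps<\eps_0\wedge\liminf g_r$. For large $r$ there is a small $s_0>0$ with $g_r(s_0)=\eps$, that is, $U_r(s_0)\asymp\eps\La_r^{-4}$. By Lemma \ref{L:stable}, $\La_r\chi_r(s_0)\le1+C\eps\le2$.

Let $s_1=s_0+c_1\La_r$ with a small absolute constant $c_1$. By \eqref{basic}, on $[s_0,s_1]$ we have $U_r\ge U_r(s_0)/2$, and hence $-\partial_s\chi_r\ge\sqrt{U_r}\ge c\sqrt\eps\,\La_r^{-2}$. Thus
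\[
\La_r\chi_r(s_1)\le1+C\eps-c\sqrt\eps\le1-c\sqrt\eps/2
\]
if $\eps$ was chosen small enough. By \eqref{geo}, $\chi_\infty(s_1)\le C_\eps/\La_r$.

Given a small $s$, choose $r$ with $\chi_\infty(s)=C_\eps/\La_r$. Then $s\le s_1$, so $U_\infty(s)\ge U_r(s_1)\ge c\chi_\infty(s)^4$. It follows that $\partial_s(1/\chi_\infty)=N_\infty/\chi_\infty^2\ge c$. Hence $\chi_\infty(s)\le C/s$, and $s=1/j$ gives the last claim.
\end{proof}

\begin{lemma}\label{L:extend}
There is $\delta>0$ such that, for large $R$, small $s>0$, and every walk $\eta$ with $|\eta|\le\delta R^\alpha$,
\[
\sum_{|x|\ge R}J(x)\,P_\infty^s\big(\eta\cap(\bar\eta+x+\om)=\emptyset\big)\ge cR^{-\alpha}.
\]
\end{lemma}
\begin{proof}
All quantities in this proof are taken at $(\infty,s)$. Partition $\Z^d$ into cubes of side $\lceil R\rceil$. Call a vertex of $\om$ \emph{sparse} if its cube contains at most $HR^\alpha$ vertices of $\om$. The other vertices occupy at most $|\om|/(HR^\alpha)$ cubes. As $d=2\alpha$, pairs of such vertices contribute at most $C|\om||\om'|/H^2$ points to $\om-\om'$. Therefore
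\[
U\le CN^2/H^2+2N\,\mu[\#\{\text{sparse vertices}\}].
\]
Fix $H$ large. Lemma \ref{L:dich} and $N\le e\chi^2$ give $\mu[\#\{\text{sparse vertices}\}]\ge c\chi^2$.

Define a measure on walks by
\[
\nu(\zeta)=e^{-s}\chi^{-2}\,\mu\big[\#\{i:\om_i\text{ is sparse and }(\om_{i+j}-\om_i)_{j\ge0}=\zeta\}\big].
\]
It has mass at least $c$, and cutting at $i$ shows that $\nu\le P$. Let $B$ be any ball of radius $2R$. For each $j$, at most $CR^\alpha$ sparse vertices $\om_i$ satisfy $\om_j-\om_i\in B$. Summing over $j$ gives
\[
\nu[\#(\zeta\cap B)]\le CR^\alpha N/\chi^2\le CR^\alpha.
\]
So the number of $x\in B_{2R}$ for which $\bar\eta+x+\zeta$ meets $\eta$ has $\nu$-integral at most $C|\eta|R^\alpha\le C\delta R^d$. There are at least $cR^d$ sites with $R\le|x|\le2R$, and each has $J(x)\ge cR^{-d-\alpha}$. The claim follows for small $\delta$.
\end{proof}

\subsection{Intersections are rare}
For $H\ge1$ define
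\[
\tau_H(R)=R^{-2d}\,\mu_R\otimes\mu_R\big[\#\big((\om-\om')\cap B_{2R}\big);\ |\om|,|\om'|\le HR^\alpha\big].
\]

\begin{lemma}\label{L:tau}
For every $H$, $\tau_H(R)\to0$ as $R\to\infty$.
\end{lemma}
\begin{proof}
Constants may depend on $H$. Let $R'=H'R$, where $H'$ is a large constant. Let $\om^{(R)}$ be the part of $\om$ before its first step longer than $2R$. Let $\mathcal E_R$ be the event that $\om^{(R)}$ and $\om'^{(R)}$ meet only at $0$, while $\om^{(2R')}$ and $\om'^{(2R')}$ also meet elsewhere. These events are disjoint along $R=(2H')^j$. We shall show that
\begin{equation}\label{disjoint}
P_\infty^s\otimes P_\infty^s(\mathcal E_R)\ge c\,e^{-4sHR^\alpha}\tau_H(R)^2 .
\end{equation}
Summing over finitely many $j$ and letting $s\downarrow0$ gives $\sum_j\tau_H((2H')^j)^2<\infty$. This proves the lemma, since $R^{2d}\tau_H(R)$ is nondecreasing.

Call a walk \emph{short} if it has positive $\mu_R$-weight and at most $HR^\alpha$ vertices. We build $\om$ from a short walk $\eta$, a step $x$, a short walk $\zeta$, a step of length at least $R'$, and an arbitrary walk. We build $\om'$ in the same way. The parts are chosen as follows.

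(a) The walks $\eta,\eta'$ meet only at $0$ and satisfy $|\bar\eta-\bar\eta'|\le2R$. Such pairs have $\mu_R\otimes\mu_R$-weight at least $cR^d\tau_H(R)$. To see this, take short walks $\xi,\xi'$ and $y\in(\xi-\xi')\cap B_{2R}$. Cut $\xi$ and $y+\xi'$ at the first vertex of $\xi$ that lies on $y+\xi'$. The two initial parts, reversed and translated, form such a pair. The two final parts have total weight at most $CR^{2\alpha}=CR^d$ by Lemma \ref{L:dich}, and the four parts determine $(\xi,\xi',y)$.

(b) Choose short walks $\zeta,\zeta'$ and a point $y\in(\zeta-\zeta')\cap B_{2R}$. The total weight is $R^{2d}\tau_H(R)$.

(c) Choose $x$ with $R'\le|x|\le2R'$, and put $x'=x+y+\bar\eta-\bar\eta'$. Then $\bar\eta+x+\zeta$ meets $\bar\eta'+x'+\zeta'$. We require that $\bar\eta+x+\zeta$ avoids $\eta$, and likewise for the primed walks. This excludes at most $2H^2R^d$ values of $x$. For large $H'$, the remaining values give $\sum_xJ(x)J(x')\ge cR^{-d-2\alpha}$.

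(d) Continue each of the two walks by Lemma \ref{L:extend} at scale $R'$, which applies for large $H'$. This gives a factor $cR^{-2\alpha}$ and absorbs the normalization of $P_\infty^s\otimes P_\infty^s$.

The resulting pair lies in $\mathcal E_R$. It determines all the choices, since in each walk the two inserted steps are the first two steps longer than $2R$. Multiplying the four factors, and using $\mu_\infty\ge\mu_R$ and $d=2\alpha$, gives \eqref{disjoint}.
\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{P:weak}]
Let $s>0$, and consider a scale with $1\le\La_R\chi_R(s)\le2$. Split $T_1$ according to whether both walks have at most $HR^\alpha$ vertices. By \eqref{basic},
\[
\frac{T_1}{\lambda_R}\le C\tau_H(R)+CR^{-2d}N_R(s)\frac{\mu_R^s[|\om|^2]}{HR^\alpha}\le C\tau_H(R)+\frac CH .
\]
By Lemma \ref{L:tau}, this is smaller than any given $\eps$ for large $R$, uniformly in $s$. Lemma \ref{L:barrier} and the limit $s\downarrow0$ show that $\La_r\chi_r\to1$.

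Now Lemma \ref{L:size} applies. With $P_r$-probability at least $1-C/H$, two independent walks both satisfy $\|\om\|\le Hr$ and $|\om|\le Hr^\alpha$. Using the Cauchy--Schwarz inequality and \eqref{basic} on the complement, we obtain
\[
r^{-d}V_r\le CH^{2d}\tau_H(Hr)+CH^{-1/2}.
\]
Let $r\to\infty$ and then $H\to\infty$. This gives $g_r\to0$, contrary to our assumption.
\end{proof}

\section{The logarithmic correction: Proof of Proposition \ref{P:q}}\label{S:log}

\subsection{Overview of proof}
Let $\om^1,\om^2,\om^3$ be independent with law $P_R$, and put $A_{ij}=\om^i-\om^j$. In addition to $T_1=Eh(A_{12})$, define
\[
T_2=\frac{E[|\om^1|\,h(A_{12})]}{\ell},\qquad
T_3=\frac{E[\#A_{13}\;h(A_{12})]}{V},\qquad
T_4=\frac1VE\sum_{y\in A_{13},\,y'\in A_{23}}h(y-y').
\]
Let $T_5$ be $T_4$ with the sum restricted to $y-y'\in A_{12}$. The difference set of $\om^1\cup(x+\om^2)$ and $\om^3$ is $A_{13}\cup(x+A_{23})$. So \eqref{deriv} and inclusion--exclusion give
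\[
\dot N/N=2\chi(\lambda-T_2),\qquad\dot U/U=2\chi(2\lambda-2T_3-T_4+T_5).
\]
With $\bar g=U/\chi^4$, equation \eqref{chidot} turns these into
\begin{equation}\label{flow}
\dot q/q=-2\chi(T_2-T_1),\qquad\dot{\bar g}/\bar g=-2\chi(2T_3+T_4-T_5-2T_1).
\end{equation}

If $d>2\alpha$, then $\chi(T_1+T_2)\le C\|h\|_\infty\chi^3\le CR^{2\alpha-d}$. Hence $q_R$ has a positive limit, and the moment bound follows from \eqref{basic}. For the rest of the section let $d=2\alpha<4$. We need two lemmas.

\begin{lemma}\label{L:mom}
For every $p\geq1$, $E_r|\om|^p\le C_p\ell_r^p$ and $E_rW^p\le C_pV_r^p$.
\end{lemma}

\begin{lemma}\label{L:second}
There are numbers $I_2,I_3$ depending on $R$, with $R^{d+\alpha}I_3$ tending to a positive limit, such that
\[
\frac1{V_R}(T_1,T_2,T_3,T_4,T_5)=(I_2,\ I_2+I_3,\ I_2+I_3,\ 2I_3,\ 0)+O\big(g_R^c\,R^{-d-\alpha}\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:q} subject to Lemmas \ref{L:mom} and \ref{L:second}]
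By Proposition \ref{P:weak}, the ratios of $g$, $\bar g$ and $\chi VI_3$ tend to positive constants. Inserting Lemma \ref{L:second} into \eqref{flow} gives
\[
\dot q/q=-2\chi VI_3+O(\bar g^{1+c}),\qquad\dot{\bar g}/\bar g=-8\chi VI_3+O(\bar g^{1+c}).
\]
The second equation shows that the derivative of $1/\bar g$ tends to a positive constant. Thus $\bar g_R\sim c/\log R$, and the error terms are integrable with respect to $\log R$. Consequently $q^4/\bar g$ has a limit in $(0,\infty)$.
\end{proof}

\subsection{Moment bounds}
\begin{lemma}\label{L:apriori}
We have $\ell_r\ge cr^\alpha/\log r$ and $V_r\ge cr^d/(\log r)^5$.
\end{lemma}
\begin{proof}
Let $G(x)=\mu_r(\bar\om=x)$ and $\mathsf B=\sum_xG(x)^2$. Since $\dot G\le G*h*G$, we have $\dot{\mathsf B}\le2\|h\|_\infty\chi^3\le C$. Hence $\mathsf B\le C\log r$.

Cut two walks at the last vertex of the first that lies on the second. The final parts meet only at their common starting point, and such pairs have total weight $N$. Thus $\chi^2\le\mathsf BN$, that is, $\ell\ge\chi/\mathsf B$.

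Let $\pi_\om(x)=\#\{(i,j):\om_i-\om_j=x\}$, so that $E\pi_\om(x)\le2\chi G(x)$. The Cauchy--Schwarz inequality gives $|\om|^2|\om'|^2\le W\sum_x\pi_\om(x)\pi_{\om'}(x)$. Take square roots and apply it again to the expectation. The result is $\ell^4\le4V\chi^2\mathsf B$.
\end{proof}

Consider two free chains. Let $A^{ab}$ be the difference set of the $a$th block of the first and the $b$th block of the second, in their actual positions. Put $\Sigma=\sum_{a,b}\#A^{ab}$, so that $\tE\Sigma=m^2V_r$. The excess $\Sigma-W$ lies between $0$ and the sum of $\#(A^{ab}\cap A^{a'b'})$ over $(a,b)\ne(a',b')$. In each term, some link shifts one set relative to the other. The link bound gives
\begin{equation}\label{overlap}
\tE[\Sigma-W]\le Cm^4r^{-d}E_rW^2,\qquad\tP(\cS^c)\le Cm^2g_r .
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:mom}]
Let $p\ge2$ be an integer. Let $(F,i)$ be either $(|\om|,1)$ or $(W,2)$, and put
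\[
f(r)=r^{-i\alpha}E_rF,\qquad f_p(r)=r^{-i\alpha}(E_rF^p)^{1/p}.
\]
Take $R=Mr$ with $M$ fixed. Bound $F$ by its sum over blocks, or over pairs of blocks, and expand the $p$th power. Terms without a repeated block factorize. The expected number of other terms is at most $C_pm^{ip-1}$, and we bound them by H\"older's inequality. For large $r$ this gives
\begin{equation}\label{rec}
f_p(Mr)^p\le C_p\big(f(r)^p+M^{-\alpha}f_p(r)^p\big),
\end{equation}
with $C_p$ independent of $M$. Fix $H$ and $M$ with $C_p(H^{-p}+M^{-\alpha})\le2^{-p}$.

If $f_p(r)>Hf(r)$, then \eqref{rec} gives $f_p(Mr)\le f_p(r)/2$. By Lemma \ref{L:apriori}, this case cannot occur at all large scales $r=M^j$.

If $f_p(r)\le Hf(r)$, then \eqref{rec} gives $f_p(Mr)\le Hf(r)/2$. In this case \eqref{chain}, \eqref{overlap}, the Cauchy--Schwarz inequality and $g_r\to0$ also give $E_RF\ge(1-o(1))m^iE_rF$. Hence $f(Mr)\ge f(r)/2$, and so $f_p(Mr)\le Hf(Mr)$.

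The second case therefore holds at all large scales $M^j$. For $M^j\le r\le M^{j+1}$, monotonicity of $\mu_r$ gives $f_p(r)\le Cf_p(M^{j+1})\le Cf(M^j)\le Cf(r)$.
\end{proof}

\subsection{Second-order terms}
\begin{proof}[Proof of Lemma \ref{L:second}]
By continuity we can choose $r$ such that $M=R/r=g_r^{-1/(4\alpha)}$. As $R\to\infty$, both $r$ and $M$ diverge. By Proposition \ref{P:weak}, the free chain has $m\sim M^\alpha=g_r^{-1/4}$. Call an error in some $T_j$ \emph{negligible} if it is $O(g_r^c\,m^2V_rR^{-d-\alpha})$ for some $c>0$.

\emph{Step 1: Passing to free chains.}
By Lemma \ref{L:mom}, the variables $|\om|/(m\ell_r)$ and $\Sigma/(m^2V_r)$ are bounded in $L^4(\tP)$. By \eqref{overlap}, both $\tP(\cS^c)$ and $\tE[\Sigma-W]/(m^2V_r)$ are $O(g_r^{1/2})$. Interpolation shows that $(\Sigma-W)/(m^2V_r)$ is $O(g_r^{1/6})$ in $L^2$. It follows that
\[
\ell_R=m\ell_r(1+O(g_r^c)),\qquad V_R=m^2V_r(1+O(g_r^c)),\qquad g_R\sim g_r .
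\]
The integrand in each $T_j$ is bounded by $\|h_R\|_\infty$ times a product of at most two factors $|\om|$ or $W$. By the Cauchy--Schwarz inequality, replacing $P_R$ by $\tP$ causes a negligible error. In $T_1,\dots,T_4$, so does replacing each set $A_{ij}$ by the multiset union of the sets $A^{ab}_{ij}$.

Each of $T_1,\dots,T_4$ is now a sum over marked blocks. The second chain carries exactly one mark. Terms with two marks on the same block lose a factor $m$, so they are negligible by Lemma \ref{L:mom}.

\emph{Step 2: The term $T_5$.}
We count pairs $(y,y')$ with $y\in A_{13}^{ak}$, $y'\in A_{23}^{bk'}$ and $y-y'\in A_{12}^{a'b'}$. The terms with $(a,b,k)=(a',b',k')$ contribute at most $m^3E_rW^2$ in expectation. In every other term, the linear relation between the three points involves some link with coefficient $\pm1$. By the link bound, these terms contribute at most $Cm^6r^{-d}E_rW^3$. Hence
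\[
T_5\le C\|h_R\|_\infty V_R\,(m^{-1}+m^2g_r),
\]
which is negligible.

\emph{Step 3: Shrinking blocks to points.}
Let $S_a^i$ be the sum of the first $a-1$ links of chain $i$. The argument of $h_R$ is $S_a^1-S_b^2+\Delta$ in $T_1,T_2,T_3$, and $S_a^1-S_k^3-S_b^2+S_{k'}^3+\Delta$ in $T_4$. Here $\Delta$ depends only on the blocks and the marked points in them. Put $\kappa=(2-\alpha)/4$. By Lemma \ref{L:size} and Doob's inequality, the maximum of $|\Delta|$ over all marks has $L^2$-norm at most $C\sqrt m\,r\le CM^{-2\kappa}R$.

Let $\rho=M^{-\kappa}R$. The law of a link dominates $c(r/\rho)^\alpha$ times the uniform law on a cube of side $\lceil\rho\rceil$ at distance of order $\rho$ from the origin. For fixed $\Delta$, the total variation distance between $S_b^2$ and $S_b^2-\Delta$ is therefore at most
\[
C|\Delta|/\rho+\exp\{-c(b-1)(r/\rho)^\alpha\}.
\]
Average first over the links of the second chain, and delete $\Delta$. The first term above causes a relative error $O(M^{-\kappa})$, by the Cauchy--Schwarz inequality. The second sums over $b$ to $O(mM^{-\kappa\alpha})$. Both errors are negligible.

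\emph{Step 4: Evaluation.}
The arguments of $h_R$ are now independent of the blocks. Since the marked blocks are distinct, their weights average to products of $\ell_r$ and $V_r$. After this averaging we restore the terms with coinciding marks, again with negligible error.

Let $\gamma$ be the law of $S_K$, which is symmetric. Summing geometric series gives
\begin{gather*}
\tE\sum_{a\le K}\delta_{S_a}=m\gamma,\qquad
\tE\Big[K\sum_{a\le K}\delta_{S_a}\Big]=m^2(\gamma+\gamma*\gamma)-m\gamma,\\
\tE\sum_{a,a'\le K}\delta_{S_a-S_{a'}}=2m^2\gamma-m\delta_0 .
\end{gather*}
Put $I_j=\sum_xh_R(x)\gamma^{*j}(x)$. The first identity yields the claimed value of $T_1$. The first two yield $T_2$ and $T_3$, and the first and third yield $T_4$.

Finally,
\[
\hat\gamma(k/R)^{-1}=1+m\chi_r\sum_x(J_R-J_r)(x)\Big[1-\cos\frac{k\cdot x}R\Big]
\longrightarrow1+c\int\frac{\psi(|y|)[1-\cos(k\cdot y)]}{|y|^{d+\alpha}}\,dy .
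\]
So $S_K/R$ converges in law to a L\'evy process evaluated at an exponential time. This law has full support, since the jump measure has positive density near the origin. By \eqref{D}, $R^{d+\alpha}h_R(x)$ is uniformly approximated by a nonzero, nonnegative, continuous and compactly supported function of $x/R$. Hence $R^{d+\alpha}I_3$ has a positive limit.
\end{proof}

\section{Walks of fixed length: Proof of Theorems \ref{T:cn}, \ref{T:stable} and \ref{T:BM}}\label{S:fixed}

\subsection{A renewal theorem}
Let $a_j^{(r)}=\mu_r(|\om|=j)$ and $a_j=a_j^{(\infty)}=c_{j-1}z_c^{j-1}$. Removing a step gives $a_j^{(r)}\le z_ca_i^{(r)}a_{j-i}^{(r)}$. Take square roots, bound the geometric mean by the arithmetic mean, and average over $i$. For $j\ge2$ this gives
\begin{equation}\label{sqrt}
a_j^{(r)}\le C\Big(\frac1j\sum_{j/3\le i\le2j/3}a_i^{(r)}\Big)^2 .
\end{equation}

Given a large $n$, set $m=(\log n)^{1/8}$ and choose $r$ with $\ell_r=n/m$. Then $\log r\sim\alpha^{-1}\log n$. Choose $s\ge0$ with $\La_r\chi_r(s)=1$. Since $E_re^{-s|\om|}\le1-s\ell_r+Cs^2\ell_r^2$, Propositions \ref{P:weak} and \ref{P:q} give
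\begin{equation}\label{par}
s\ell_r\le Cg_r,\qquad sn\to0,\qquad P_r^s\le(1+Cg_r)P_r,\qquad n^2r^{-d}\le Cm^2q_r^2r^{2\alpha-d}\to0 .
\end{equation}
Let $\p$ be the law of $|\om|$ under $P_r^s$. Its moments are asymptotic to those under $P_r$. In this section $\ell\sim\ell_r$ denotes its mean.

\begin{lemma}\label{L:p}
For $|t|\le\pi$ and $j\ge\ell$,
\[
|\hat\p(t)|\le1-c\min(1,\ell^2t^2),\qquad\|\p\|_2^2\le\frac{Cm^4}\ell,\qquad\p(j)\le\frac{Cm^2}\ell P_r(|\om|\ge j/3)^2 .
\]
\end{lemma}
\begin{proof}
Let $\phi_\rho(t)=E_\rho e^{it|\om|}$. For a large fixed $M$, the bound $P_\rho\ge cP_{\rho/M}$ and Markov's inequality give $P_\rho(|\om|\le\ell_\rho/2)\ge c$. So the variance of $|\om|$ is at least $c\ell_\rho^2$. Together with the third moment bound, this gives $\delta>0$ such that $|\phi_\rho(t)|\le1-c\ell_\rho^2t^2$ for $\ell_\rho|t|\le\delta$. The same argument applies to $\hat\p$.

For $|t|\ge\delta/\ell_r$ it suffices to show $|\phi_r(t)|\le1-c$, since $\hat\p-\phi_r=O(g_r)$. By \eqref{deriv},
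\[
\dot\phi=\chi\lambda(\phi^2-\phi)+O(g),\qquad\chi\lambda\to\alpha .
\]
So there is $r_1$ such that the bound $|\phi_\rho(t)|\le1-c\delta^2$, once valid at some $\rho\ge r_1$, persists for all larger $\rho$. If $|t|\le\delta/\ell_{r_1}$, it is valid at a scale $\rho\in[r_1,r]$ with $\ell_\rho|t|=\delta$. The remaining $t$ are bounded away from $0$. For them, note that $a_{j+1}^{(r)}\le z_ca_j^{(r)}$, whence $\sum_j\min(a_j^{(r)},a_{j+1}^{(r)})\ge c\chi_r$. This implies $|\phi_r(t)|\le1-c(1-\cos(t/2))$.

Write $a_{\le j}=\sum_{i\le j}a_i$. Cutting at the first link gives $a_{\le j}\le a_{\le j}^{(\rho)}(1+\La_\rho a_{\le j})$. For large $j$ choose $\rho$ with $\ell_\rho=2j$. The Paley--Zygmund inequality gives $\La_\rho a^{(\rho)}_{\le j}\le1-c$, so that $a_{\le j}\le C\chi_\rho\le Cj(\log j)^{1/4}$. By \eqref{sqrt}, $a_j\le C(\log(2+j))^{1/2}$ for all $j$. The bound on $\|\p\|_2^2$ now follows from $\p(j)\le Ca_j/\chi_r$ and Jensen's inequality. The last bound follows from \eqref{sqrt} and $\chi_r\le Cm^2\ell$.
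\end{proof}

\begin{lemma}\label{L:renewal}
Let $u=\sum_{K\ge1}\p^{*K}$. For each $\delta>0$, $u(j)\sim1/\ell$ uniformly in $j\in[\delta n,n]$.
\end{lemma}
\begin{proof}
Let $k=\lceil\sqrt m\rceil$. The terms with $K<k$ sum to at most $k^2\max_{i\ge\delta n/k}\p(i)$. Since $n/k\sim\ell\sqrt m$, this is $o(1/\ell)$ by Lemma \ref{L:p} and the moment bounds.

Let $f(z)=\sum_i\p(i)z^i$. The other terms have generating function
\[
\frac{f^k}{1-f}=\frac{f^k}{\ell(1-z)}+f^k\Phi,\qquad\Phi=\frac1{1-f}-\frac1{\ell(1-z)} .
\]
The $j$th coefficient of the first summand is $\ell^{-1}\sum_{i\le j}\p^{*k}(i)$. It is asymptotic to $1/\ell$ because $k\ell=o(n)$.

The function $\Phi$ extends continuously to the closed unit disc, and $|\Phi(e^{it})|\le C$. For small $\ell|t|$ this bound follows from $|1-f-\ell(1-z)|\le C\ell^2|1-z|^2$, and for other $t$ from Lemma \ref{L:p}. So every coefficient of $f^k\Phi$ is bounded in modulus by
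\[
C\int_{-\pi}^\pi|\hat\p(t)|^k\,dt\le\frac C{\ell\sqrt k}+C(1-c)^{k-2}\|\p\|_2^2=o(1/\ell).\qedhere
\]
\end{proof}

\subsection{Comparison with an infinite chain}
Consider an infinite chain of independent blocks with law $P_r^s$ and independent links with law $(J-J_r)/\La_r$. Let $\mathcal R_n$ be the event that its $n$th vertex ends a block. This event has probability $u(n)$. Since $\La_r\chi_r(s)=1$, every walk $\om$ with $n$ vertices satisfies
\begin{equation}\label{rep}
e^{-sn}\mu_\infty(\om)=\La_r^{-1}\,\mathrm{Prob}(\mathcal R_n,\ \text{the first $n$ vertices form }\om).
\end{equation}
Given the blocks, the link bound shows that the first $n$ vertices are distinct with probability at least $1-Cn^2r^{-d}$. This tends to $1$ by \eqref{par}.

\begin{proof}[Proof of Theorem \ref{T:cn}]
Summing \eqref{rep} over $\om$ gives $a_n\sim u(n)/\La_r\sim1/(\La_r\ell_r)\sim1/q_r$. Now apply Proposition \ref{P:q}.
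\end{proof}

By \eqref{rep}, $\Q_{n-1}$ is within total variation distance $o(1)$ of the chain conditioned on $\mathcal R_n$. Fix $\delta>0$, and stop the chain at the end of the block that contains vertex $\lceil(1-2\delta)n\rceil$. Let $n'$ be the number of vertices so far. With probability tending to $1$ we have $n'\le(1-\delta)n$, because the block lengths have mean $\ell\sim n/m$ and second moment $O(\ell^2)$. On this event the conditioning multiplies the law of the stopped chain by $u(n-n')/u(n)$, which tends to $1$. So on the time interval $[0,1-2\delta]$, the walk and the unconditioned chain are asymptotically equal in total variation.

By reversal, the last $2\delta n$ steps of the walk have the same diameter in law as the first $2\delta n$. Letting $\delta\downarrow0$, we see that it suffices to prove Theorems \ref{T:stable} and \ref{T:BM} for the unconditioned chain.

In that chain, the $j$th link is taken at time $j\ell+o(n)$, uniformly in $j\le2m$, in probability. We use Skorokhod's theorem \cite[Theorem 16.14]{Kal}: if the sums of $\lfloor m\rfloor$ terms in a row-wise i.i.d.\ array converge in law to a L\'evy process at time $1$, then the partial sum processes converge to that process.

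\begin{proof}[Proof of Theorem \ref{T:stable}]
We have $b_n^\alpha\sim v_\alpha z_c\,na_n\sim v_\alpha z_c\,m/\La_r$, so $b_n\asymp m^{1/\alpha}r$. By Lemma \ref{L:size} and Doob's inequality, the first $2m$ blocks change the path by $O(\sqrt m\,r)=o(b_n)$ in supremum norm, in probability. For a link $Y$,
\[
m\big(1-Ee^{ik\cdot Y/b_n}\big)=\frac m{\La_r}\sum_x(J-J_r)(x)\Big[1-\cos\frac{k\cdot x}{b_n}\Big]\longrightarrow|k|^\alpha,
\]
since $J_r$ contributes only $O(mr^2/b_n^2)$. Skorokhod's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:BM}]
Let $Q=\mu_r[|\bar\om|^2]$. Cutting at a marked vertex and using symmetry gives $\mu[|\om||\bar\om|^2]\le2\chi Q$. Marking a step as in \eqref{deriv} then gives
\[
\dot Q=2\lambda\chi Q+\chi^2\sum_x|x|^2h(x)+O\big(\|h\|_\infty(r^2\chi^4+\chi^3Q)\big).
\]
So $y=Q/\chi^2$ satisfies $\dot y=(c+o(1))r^{2-\alpha}+O(r^{2\alpha-d})y$. It follows that $\sigma_r^2:=E_r|\bar\om|^2$ is asymptotic to a positive multiple of $r^\alpha$ if $\alpha>2$, and of $r^2\log r$ if $\alpha=2$.

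Apply the inequalities of Doob and Rosenthal to the free chain with $R=Mr$. They give
\[
E_R\|\om\|^4\le CM^{2\alpha}\sigma_r^4+CM^\alpha E_r\|\om\|^4+C_Mr^4,
\]
with $C$ independent of $M$. Iterating as in Lemma \ref{L:size} yields $E_r\|\om\|^4\le C\sigma_r^4$.

Take $b_n^2=m\sigma_r^2/d$, which has the stated asymptotics. The block displacements are isotropic by lattice symmetry. They satisfy Lyapunov's condition, and no single block has size comparable to $b_n$, with probability tending to $1$. With the same probability, the first $2m$ links are all shorter than $mr$. Their truncated variances sum to $O(mr^2\log m)=o(b_n^2)$, so they do not affect the limit. Skorokhod's theorem again finishes the proof.
\end{proof}

\section{Below the critical dimension: Proof of Theorem \ref{T:no}}\label{S:no}

Let $d<2\alpha<4$, and suppose that $X_n$ converges to $X^{(\alpha)}$ for a nondecreasing sequence $b_n$. Necessarily $b_n\to\infty$. We shift the index so that $b_n$ belongs to walks with $n$ vertices, and put $\beta_n=b_n^\alpha/(v_\alpha z_c)$. Then $\beta_nJ$, rescaled in space by $b_n$, converges away from the origin to the jump measure $\Pi$ of $X^{(\alpha)}$. We first show that blocks are asymptotically free, and then that this is impossible.

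\begin{lemma}\label{L:free}
If $s\to0$ and $\La_r\chi_\infty(s)\asymp1$, then $\chi_r(s)^{-1}\sim\chi_\infty(s)^{-1}+\La_r$, and $\|\om\|/r$ is tight under $P_\infty^s$.
\end{lemma}
\begin{proof}
The ratio $a_n^{(r)}/a_n$ is the expectation of the product of $\psi(|x|/r)$ over all steps $x$. When $r/b_n$ converges to a positive limit, this is a bounded continuous functional of $X_n$. By the assumed convergence and monotonicity in $r$,
\begin{equation}\label{nolong}
a_n^{(r)}/a_n=e^{-\La_r\beta_n}+o(1)\quad\text{as $n\to\infty$, uniformly in }r .
\end{equation}
Next let $0\le t<t'\le1$ and $\La_r\beta_n\to\xi\in[0,\infty)$, where we take $r=\infty$ if $\xi=0$. We claim that
\begin{equation}\label{conv}
\frac1{a_n\beta_n}\sum_{tn<k<t'n}a_k^{(r)}a_{n-k}\longrightarrow\int_t^{t'}e^{-\xi v}\,dv .
\end{equation}
Consider walks made of two pieces of diameter at most $Hb_n$, joined by a step longer than $3Hb_n$ at a time in $(tn,t'n)$. Insert the factors $\psi$ in the first piece. The pieces avoid each other automatically. So the expectation equals the left side of \eqref{conv}, with the diameters restricted, multiplied by $\beta_n\sum_{|x|>3Hb_n}J(x)\sim\Pi(|x|>3H)$.

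For all but countably many $H$, this expectation converges to its analogue for $X^{(\alpha)}$. As the jumps of $X^{(\alpha)}$ form a Poisson process, the analogue is $\Pi(|x|>3H)$ times a quantity that tends to the right side of \eqref{conv} as $H\to\infty$. By tightness and monotonicity of $b_n$, the diameter restrictions remove a fraction of $a_ka_{n-k}$ that vanishes as $H\to\infty$, uniformly in $k<n$. This proves \eqref{conv}, first for $r=\infty$ and then in general.

Compare \eqref{conv} for $\xi=0$ and $\xi=1$, using \eqref{nolong} and monotonicity. For $0<t<t'<1$ this gives $\limsup\beta_{\lfloor tn\rfloor}/\beta_n\le t'$ and $\liminf\beta_{\lfloor t'n\rfloor}/\beta_n\ge t$. So $\beta_n$ is regularly varying with index $1$.

We now show that $x_n:=a_{\le n}/\beta_n\asymp1$. By \eqref{conv}, $a_{\le n}^2\le C\beta_na_{\le2n}$, that is, $x_{2n}\ge cx_n^2$. A large value of $x_n$ would therefore contradict $a_n^{1/n}\to1$. Taking $t=\frac13$ and $t'=\frac23$ in \eqref{conv} gives $a_{\le3n/2}\le(1+Cx_n)a_{\le n}$. If $x_n$ were small for some large $n$, it would stay small along the iterates of $n\mapsto\lfloor3n/2\rfloor$. Then $a_{\le n}$ would grow by a factor at most $5/4$ per iterate, contradicting $a_{\le n}\ge n$.

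Consequently $\chi_\infty(s)\asymp\beta_{\lfloor1/s\rfloor}$, and under $P_\infty^s$ the variable $s|\om|$ is tight in $(0,\infty)$ with exponential upper tail. This gives the tightness of $\|\om\|/r$. For $n\asymp1/s$, \eqref{nolong} and \eqref{conv} give
\[
\La_r\sum_{k<n}a_k^{(r)}a_{n-k}=a_n-a_n^{(r)}+o(a_n).
\]
For every $n$ the left side is at most $C\La_r\beta_na_n$. Multiplying by $e^{-sn}$ and summing, we obtain $\La_r\chi_r\chi_\infty=\chi_\infty-\chi_r+o(\chi_\infty)$ at the parameter $s$. This is the first claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:no}]
Define $s_r$ by $\La_r\chi_\infty(s_r)=1$. By Lemma \ref{L:free}, $\La_r\chi_r(s_r)\to\frac12$. Let $w_r\ge1$ be the largest integer such that $W\ge w_r$ with probability at least $\frac12$, for two independent walks with law $P_r^{s_r}$.

Consider first the free chain with $R=\infty$ and $s=s_r$. It has $\theta\to\frac12$, and $\tP(\cS)\to1$ by \eqref{chain}. So, given $K\ge3$, its first and third blocks meet with probability $o(1)$. The vector from the end of the first block to the start of the third is the sum of two links and a block displacement. By tightness of the latter, it takes each value in $B_{Hr}$ with probability at least $c_Hr^{-d}$. Hence $E_r^{s_r}\#((\om-\om')\cap B_{Hr})=o(r^d)$ for every $H$. Using tightness once more, we conclude that
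\begin{equation}\label{small}
w_r=o(r^d).
\end{equation}

Now take $R=Mr$ with $M$ large and fixed, and $s=s_R$. Lemma \ref{L:free} gives $m\to(M^\alpha+1)/2$ and $\tP(\cS)\to1$. It also gives $P_r^{s_R}\ge\frac13P_r^{s_r}$ for large $r$, since $s_R\le s_r$.

Let $k=\lfloor M^\alpha/50\rfloor$. Two independent free chains both have at least $k$ blocks with probability at least $0.9$. Given this, for each $a,b\le k$ we have $\#A^{ab}\ge w_r$ with probability at least $1/18$. Pairs with no common block are independent. By Chebyshev's inequality, for large $k$ there are at least $k^2/20$ such pairs with probability at least $0.9$.

For each such pair select $w_r$ points of $A^{ab}$, by a translation covariant rule that depends only on the two blocks. By the link bound and \eqref{small}, the expected total size of the pairwise overlaps is at most $Ck^4w_r^2r^{-d}=o(w_r)$. So $W\ge k^2w_r/30$ with probability at least $0.8-o(1)$.

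Since $2\alpha>d$, we can choose $M$ with $k^2/30\ge2M^d$. Then $w_{Mr}\ge2M^dw_r$ for all large $r$, which contradicts \eqref{small}.
\end{proof}

\end{document}
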